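\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}[1]{{\mathbf P}\left\{#1\right\}}
\newcommand{\E}[1]{{\mathbf E}\left[#1\right]}
\newcommand{\eps}{\epsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CL}{\mathrm{CL}}

\begin{document}

\title[Canonical labelling in a fractional isomorphism class]{Canonical labelling of random graphs in a fractional isomorphism class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two graphs are \emph{fractionally isomorphic} if colour refinement does not distinguish them. We show that graph isomorphism is easy on average inside every fractional isomorphism class. More precisely, we give a deterministic canonical labelling algorithm such that, for every graph $G_0$ on $n$ vertices, its expected running time on a uniformly random graph fractionally isomorphic to $G_0$ is at most $n^{C}$, where $C$ is an absolute constant. Nothing is assumed about the degrees, or about the number or the sizes of the colour classes. The main step is to show that, after individualizing a single vertex, the colour classes of more than logarithmic size in its component span only trees and unicyclic graphs.
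\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{coloured graph} is a simple graph together with an ordered partition of its vertex set, whose parts we call \emph{cells}. Isomorphisms are required to preserve the colours, and an uncoloured graph is one with a single cell. Write $\deg(x,Y)$ for the number of neighbours of a vertex $x$ in a set $Y$. A partition $P$ is \emph{equitable} if for all $X,Y\in P$ there is a number $d(X,Y)$ such that $\deg(x,Y)=d(X,Y)$ for every $x\in X$. We call $d$ the \emph{quotient matrix}, and write $\cG(P,d)$ for the set of graphs for which $P$ is equitable with quotient matrix $d$. A uniformly random element of $\cG(P,d)$ consists of independent random regular graphs inside the cells and random biregular graphs between them.

A round of \emph{colour refinement} splits each cell according to the degrees of its vertices into the current cells, and orders the pieces lexicographically by these degrees. Repeating this until nothing changes yields the \emph{stable partition}, which is the coarsest equitable partition refining the initial colouring. Two coloured graphs are \emph{fractionally isomorphic} if the cells of their stable partitions can be matched so as to preserve sizes, initial colours and quotient matrices. For uncoloured graphs this holds exactly when the adjacency matrices satisfy $AS=SA'$ for some doubly stochastic $S$ \cite{Tin,RSU}, exactly when the graphs satisfy the same sentences of two-variable counting logic \cite{IL}, and exactly when every tree has the same number of homomorphisms to both \cite{Dvo}.

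A \emph{canonical labelling algorithm} computes, for each coloured graph on $n$ vertices, a bijection from its vertex set to $[n]=\{1,\ldots,n\}$, in such a way that isomorphic inputs become identical when relabelled. Such an algorithm solves the graph isomorphism problem. Babai, Erd\H os and Selkow \cite{BES} showed that for almost all graphs the stable partition consists of singletons, so that colour refinement already provides a canonical labelling. Their theorem says nothing about the inputs that are actually difficult, which are those whose fractional isomorphism class contains many non-isomorphic graphs. This leaves the question of whether some fractional isomorphism class is hard \emph{on average}. The classes with a single cell are those of regular graphs, and almost all regular graphs of each degree were only recently shown to be easy \cite{IMMPTZ}.

We prove that no class is hard on average. If a coloured graph has stable partition $P$ and quotient matrix $d$, then refinement from the same initial colouring runs identically on all graphs in $\cG(P,d)$. Call a random coloured graph on $[n]$ \emph{refinement-invariant} if, conditionally on its initial colouring, its stable partition $P$ and its quotient matrix $d$, it is uniformly distributed on $\cG(P,d)$.

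\begin{thm}\label{thm:main}
There is a constant $C$ such that for every integer $q\ge1$ there is a deterministic canonical labelling algorithm, correct on all coloured graphs, whose running time $T$ satisfies
\[
\E{T(G)^q}^{1/q}\le n^{Cq}
\]
for every $n\ge2$ and every refinement-invariant random coloured graph $G$ on $[n]$.
\end{thm}

The algorithm is not told the distribution. Each of the following random graphs is refinement-invariant, so taking $q=1$ we obtain:

\begin{cor}\label{cor:models}
One algorithm canonically labels each of the following random graphs on $[n]$ in expected time at most $n^C$.
\begin{enumerate}
\item A uniformly random graph fractionally isomorphic to an arbitrary coloured graph $G_0$.
\item A uniformly random lift, with any number of sheets, of an arbitrary simple graph, with the fibres as colours.
\item A uniformly random graph in which every vertex receives a prescribed colour after $h$ rounds of refinement, for any $h$ and any feasible prescription. (This is the neighbourhood structure model of \cite{SSSS}. The case $h=1$ prescribes the degrees.)
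\item A random graph whose probability mass function is an arbitrary function of the numbers of homomorphisms from trees.
\end{enumerate}
\end{cor}

No Weisfeiler--Leman algorithm of bounded dimension has the first of these properties. Indeed, for each $k$, Cai, F\"urer and Immerman \cite{CFI} construct non-isomorphic coloured graphs $A$ and $A'$ that the $k$-dimensional algorithm does not distinguish. Let $G_0$ consist of $m$ copies of $A$ with disjoint sets of colours. A random graph fractionally isomorphic to $G_0$ consists of $m$ pieces with independent isomorphism types, so with probability tending to $1$ as $m\to\infty$ some piece is a copy of $A$. Replacing this piece by $A'$ changes the isomorphism type, and the $k$-dimensional algorithm does not detect the change.

\subsection{Individualizing one vertex}

Theorem \ref{thm:main} rests on a structural result. Call $\cG(P,d)$ \emph{sparse} if $d(X,Y)\le|Y|/2$ for all $X,Y\in P$. To \emph{flip} a graph in $\cG(P,d)$, we exchange edges and non-edges between $X$ and $Y$ (inside $X$, if $X=Y$) whenever $d(X,Y)>|Y|/2$. Flipping maps $\cG(P,d)$ bijectively to a sparse class.

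Given a graph $H$, a partition $P$ and a vertex $v$, let $P^v$ be the stable partition obtained by making $\{v\}$ a new first cell of $P$ and then refining. A \emph{pseudoforest} is a graph in which every component contains at most one cycle.

\begin{thm}\label{thm:structure}
There are constants $\kappa,c>0$ such that the following holds for all integers $n\ge2$ and $L\ge\kappa\log n$. Let $H$ be a uniformly random element of a non-empty sparse class $\cG(P,d)$ on at most $n$ vertices, and let $U$ be the union of the cells of $P$ of size at least $L$. Fix $v\in U$, and let $K$ be the vertex set of the component of $H[U]$ containing $v$. Then with probability at least $1-e^{-cL}$, the vertices of $K$ which lie in cells of $P^v$ of size at least $L$ induce a pseudoforest in $H$.
\end{thm}

One vertex suffices however many cells there are. On the other hand, we cannot ask that all cells in $K$ become small. If $H$ is a union of $L$ large stars and $v$ is the centre of one of them, then the neighbours of $v$ remain in one cell. We have not tried to optimize the constants in either theorem, and those given by the proofs are far from practical.

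\subsection{Related work}

In the worst case, isomorphism testing and canonical labelling can be done in quasipolynomial time \cite{Bab16,Bab19}, and in polynomial time for graphs of bounded degree \cite{BL}. The fractional isomorphism classes which contain only one isomorphism type were characterized in \cite{AKRV,KSS}.

Babai and Ku\v cera \cite{BK} strengthened \cite{BES} to a linear expected time algorithm for $G(n,1/2)$. Sparser binomial random graphs were treated in \cite{Bol,CP,LM,GRS}, and the remaining edge probabilities were covered by Anastos, Kwan and Moore \cite{AKM} and by Verbitsky and Zhukovskii \cite{VZ}. The papers \cite{GRS,AKM} also label randomly perturbed graphs. All of these models have independent edges, whose fluctuations break up the cells. In a fractional isomorphism class these fluctuations have been conditioned away.

Random regular graphs of small degree were handled by Bollob\'as \cite{Bol} and Ku\v cera \cite{Kuc}. The closest work to ours is that of Isaev, Makai, McKay, Pra{\l}at, Tan and Zhukovskii \cite{IMMPTZ}. They proved that for every degree between a large constant and $n/2$, with high probability refinement turns every non-trivial colouring of a random regular graph into a partition into singletons. This gives a polynomial time algorithm which succeeds with high probability. In that setting their structural conclusion is stronger than ours, and their algorithm is much faster. Our results allow any number of cells of any sizes, and they bound the expected running time. We know of no earlier average-case result for general classes $\cG(P,d)$.

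\subsection{Our approach}

\subsubsection{Switching and trading}
We expose $H$ only as far as colour refinement does. After each round, $H$ is uniform among the graphs with certain degrees into certain sets. These degrees may be very irregular, so we use no enumeration formulas. We use only switchings, as in McKay \cite{McK}, and \emph{trades}, which redistribute the neighbours of two vertices between them. Trades come from the sampling algorithms of Verhelst \cite{Ver} and Strona et al.\ \cite{Str}; see \cite{CBS} for the undirected version.

\subsubsection{Following the refinement backwards}
If the conclusion of Theorem \ref{thm:structure} fails, then some large cells of $P^v$ span a graph with minimum degree at least two and with a vertex of degree at least three. Suppose that after round $t$ each of these cells has been identified up to a few extra vertices. A first moment argument, which uses the vertices of degree at least three, shows that the cells then have short descriptions. We can therefore afford a union bound, and switching shows that they were already identified up to a few extra vertices after round $t-1$. Going back to the start, they make up almost all of the cells of $P$ that contain them. This property spreads along the edges of $H[U]$ until it reaches $\{v\}$, where it is false.

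\subsubsection{Handling the small cells}
Flipping is a standard device \cite{KSS}, and the plan of using a simply exponential algorithm on parts of logarithmic size appears in \cite{AKM}. Here the small cells can form a large connected graph, to which the large components are attached. We deal with this using the canonization algorithm of Schweitzer and Wiebking \cite{SW}, together with their technique of replacing a substructure by its coset of canonical labellings.

\subsection{Notation and outline}

Logarithms are natural. We write $N(X)$ for the set of vertices with a neighbour in $X$, which may meet $X$, and we put $e(X,Y)=\sum_{x\in X}\deg(x,Y)$. If $X$ is a union of cells of an equitable partition, then so is $N(X)$.

Section \ref{sec:round} contains the estimates for a single round of refinement. We combine them in Section \ref{sec:large} to prove Theorem \ref{thm:structure}. In Section \ref{sec:alg} we describe the algorithm and prove Theorem \ref{thm:main}.

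\section{One Round of Refinement}\label{sec:round}

In this section and the next we work in the setting of Theorem \ref{thm:structure}. Fix $\eps\le10^{-4}$ so small that $x/9\ge(ex)^{0.95}$ for all $x\ge1/\eps$. Then
\begin{equation}\label{eq:eps}
\left(\frac{N}{9k}\right)^k\ge\binom Nk^{0.95}\qquad\text{whenever }1\le k\le\eps N.
\end{equation}
Set $r=\lceil\eps L/10\rceil$. We take $\kappa$, and hence $L$, large in terms of $\eps$; in particular $5r+1\le\eps L$. An event is \emph{negligible} if its probability is at most $n^{O(1)}e^{-\Omega(L)}$, with constants depending only on $\eps$. It suffices to show that the conclusion of Theorem \ref{thm:structure} holds outside a negligible event.

\subsection{Histories and trades}

Let $P_{-2}=P_{-1}=P$, let $P_0$ be obtained from $P$ by splitting off $\{v\}$, and for $t\ge0$ let $P_{t+1}$ be obtained from $P_t$ by one round of refinement. Then $P_t=P^v$ for all $t\ge n-1$. For $t\ge-1$, we call the cells of $P_t$ the \emph{$t$-cells}, and the cells of $P_{t-1}$ the \emph{$t$-blocks}. The cells of $P^v$ are the \emph{final cells}. For a final cell $Y$, we write $Y_t$ for the $t$-cell containing it.

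The \emph{history} $\cH_t$ consists of $P_{t-1}$ and the degrees of all vertices into all $t$-blocks. It determines $P_t$, and vertices in the same $t$-cell have the same degree into each $t$-block.

\begin{obs}\label{obs:uniform}
Conditionally on $\cH_t$, the graph $H$ is uniform among all graphs with the given degrees into the given $t$-blocks.
\end{obs}

Indeed, a graph with these degrees has the same degrees as $H$ into the cells of every coarser partition. So it lies in $\cG(P,d)$ and, by induction, it produces the same partitions $P_0,\ldots,P_t$.

Let $x\ne x'$ lie in the same $t$-cell and let $B$ be a $t$-block. Let $\Delta=\Delta(x,x',B)$ be the set of vertices of $B\setminus\{x,x'\}$ adjacent to exactly one of $x$ and $x'$. Exactly half of $\Delta$ is adjacent to $x$. A \emph{trade between $x$ and $x'$ in $B$} chooses any half of $\Delta$, joins it to $x$ only, and joins the other half to $x'$ only. A trade preserves $\Delta$, the history $\cH_t$, and the degree of every vertex other than $x,x'$ into every $t$-cell. It also preserves the matrix
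\[
M_t=\big(e(C,C')\big)_{C,C'\in P_t}.
\]
By Observation \ref{obs:uniform}, a uniformly random trade preserves the law of $H$ given $\cH_t$.

Suppose that $W\subseteq B$ contains both or neither of $x,x'$, and let $\xi$ be the value of $\deg(x,W)-\deg(x',W)$ after a uniformly random trade. Then $\xi$ is the sum of $|W\cap\Delta|$ signs drawn without replacement from an urn with $|\Delta|/2$ of each sign. Its law is thus symmetric and log-concave on a progression with difference two. Hoeffding's comparison with sampling with replacement \cite{Hoe} gives
\begin{equation}\label{eq:mgf}
\E{e^{\lambda\xi}}\le e^{\lambda^2|W|/2}\qquad\text{for all real }\lambda.
\end{equation}
We also have
\begin{equation}\label{eq:anti}
\p{\xi\ne0}\ge1/3\qquad\text{if $\Delta$ meets both $W$ and $B\setminus W$.}
\end{equation}
This is clear if $|W\cap\Delta|$ is odd. If $|W\cap\Delta|=2i$ and $|\Delta\setminus W|=2j$, it holds because $\p{\xi=2}=\p{\xi=-2}=\frac{i}{i+1}\cdot\frac{j}{j+1}\,\p{\xi=0}\ge\frac14\p{\xi=0}$.

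The next lemma is a version of the known fact that making a degree sequence more even does not decrease the number of graphs realizing it (see, e.g., \cite{IMMPTZ}).

\begin{lem}\label{lem:balance}
Condition on $\cH_t$. Let $C$ be a $t$-cell, let $W$ be a fixed set which contains $C$ or is disjoint from it, and let $Z=(\deg(x,W))_{x\in C}$. Let $\cE$ be an event of positive probability which is invariant under trades between vertices of $C$ in blocks that meet $W$. If $z_x>z_{x'}$, and $z'$ is obtained from $z$ by moving one unit from coordinate $x$ to coordinate $x'$, then $\p{Z=z'\mid\cE}\ge\p{Z=z\mid\cE}$.
\end{lem}

\begin{proof}
Partition $\cE$ into classes of graphs which differ by trades between $x$ and $x'$ in blocks meeting $W$. On each class, $Z_x+Z_{x'}$ and all other coordinates of $Z$ are constant. The difference $Z_x-Z_{x'}$ is a sum of independent variables $\xi$ as above, one for each block, so it is symmetric and log-concave on a progression with difference two. The result follows since $|z'_x-z'_{x'}|\le z_x-z_{x'}$.
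\end{proof}

As a first application, we show that degrees into a set rarely take the values $0$ and $a\ge2$ without also taking other values.

\begin{lem}\label{lem:polar}
Outside a negligible event, there are no $0\le t\le n$, $t$-cell $C$, union $W$ of at most two $t$-cells, and integer $a\ge2$ for which at least $L$ vertices of $C$ have exactly $a$ neighbours in $W$, at least $r$ have none, and at most $4r$ have any other number.
\end{lem}

\begin{proof}
Condition on $\cH_t$ and fix $C$, $W$ and $a$. Given a degree vector $z$ of the stated kind, choose $r$ entries equal to $a$ and move one unit from each of them, one to each of the first $r$ zero entries. This gives at least $\binom Lr$ different vectors $z'$, each at least as likely as $z$ by Lemma \ref{lem:balance}. Since $a\ge2$, the altered entries are among the at most $6r$ entries of $z'$ outside $\{0,a\}$. Each such entry was either unaltered, or was $0$, or was $a$. So each $z'$ arises from at most $3^{6r}$ vectors $z$, and the probability in question is at most $3^{6r}/\binom Lr\le(729r/L)^r\le e^{-r}$. Now sum over $t$, $C$, $W$ and $a$.
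\end{proof}

\subsection{Bounding degrees into large cells}

The following lemma is the only place where we use that $\cG(P,d)$ is sparse.

\begin{lem}\label{lem:density}
Outside a negligible event, for every $0\le t\le n$, every $t$-block $B$ and every $t$-cell $C$ with $|B|,|C|\ge L/2$, each vertex of $B$ has at most $0.8|C|$ neighbours in $C$.
\end{lem}

\begin{proof}
Let $\ell=\lceil L/100\rceil$. Let $X,Y\in P$, possibly equal, with $|X|\ge L/2$. Fix $\ell$-sets $W\subseteq Y$ and $A,A'\subseteq X\setminus W$. Pair the vertices of $A\setminus A'$ with those of $A'\setminus A$, and perform a uniformly random trade in $Y$ between each pair in turn, at time $t=-1$. The resulting graph has the law of $H$. A trade does not alter the edges from the other pairs to $W$, so applying \eqref{eq:mgf} to each pair in turn gives
\[
\p{e(A,W)-e(A',W)>\ell^2/20}\le e^{-\ell^2/800}.
\]
There are at most $n^{3\ell}$ choices of $A,A',W$, so outside a negligible event none of these differences exceeds $\ell^2/20$. By sparseness, the average of $e(A',W)$ over $A'$ is at most $\ell^2\frac{|X|/2}{|X|-\ell}\le0.55\ell^2$. Hence $e(A,W)\le0.6\ell^2$ for all such $A$ and $W$.

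Given $B$ and $C$ as in the statement, take an $\ell$-set $A\subseteq B$ and average over $W\subseteq C\setminus A$. We find a vertex $x'\in B$ with $\deg(x',C)\le0.6|C|+\ell\le0.63|C|$.

It remains to compare $x'$ with the other vertices of $B$. Fix $t$ and distinct vertices $x,x',u$. Condition on $\cH_{t-1}$, and suppose that $x$ and $x'$ lie in the same $(t-1)$-cell. Let $W$ be the $t$-cell of $u$ with $x$ and $x'$ removed. A trade between $x$ and $x'$ in the $(t-1)$-block of $u$ does not change the degree of any other vertex into any $(t-1)$-cell, so it does not change $W$. Applying \eqref{eq:mgf} within each class of graphs related by such trades, we get
\[
\p{|W|\ge L/3\text{ and }\deg(x,W)-\deg(x',W)>|W|/10}\le e^{-L/600}.
\]
Outside a negligible event this occurs for no $t,x,x',u$. Every $x\in B$ then satisfies $\deg(x,C)\le0.63|C|+0.1|C|+1\le0.8|C|$.
\end{proof}

\subsection{Cells which almost survive a round}

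If the neighbourhoods of a large cell are split, then in the next round the cell itself should be split substantially.

\begin{lem}\label{lem:nosplit}
Outside a negligible event, the following holds for every $0\le t\le n$, every $t$-block $B$ and every $t$-cell $C$ with $|B|,|C|\ge L/2$. If a $(t+1)$-cell $C'\subseteq C$ has $|C'|\ge(1-\eps)|C|$, then $N(C')\cap B$ is contained in a single $t$-cell.
\end{lem}

\begin{proof}
Condition on $\cH_t$, and fix $B$, $C$ and a $t$-cell $D\subseteq B$. Call $H$ \emph{bad} if no vertex of $B$ has more than $0.8|C|$ neighbours in $C$, and there is a set $C'\subseteq C$ with $|C'|\ge(1-\eps)|C|$ whose vertices all have the same degree into $D$ and all have neighbours in both $D$ and $B\setminus D$. By Lemma \ref{lem:density}, it is enough to show that $H$ is bad with probability $e^{-\Omega(L)}$.

Let $m=\lfloor|C|/8\rfloor$ and $\gamma=1/4000$. Let $\pi$ be a sequence of $m$ disjoint pairs of vertices of $C$, with union $T$. A pair $(x,x')$ of $\pi$ is \emph{active} if $\Delta(x,x',B)\setminus T$ meets both $D$ and $B\setminus D$. It is \emph{uneven} if $\deg(x,D)\ne\deg(x',D)$. Put
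\[
\Phi(H,\pi)=\tfrac13\#\{\text{active pairs}\}-\#\{\text{uneven pairs}\}.
\]

First fix $\pi$, and perform a uniformly random trade in $B$ between each pair in turn. None of these trades changes which pairs are active, and a trade between one pair does not change whether another pair is uneven. By \eqref{eq:anti}, an active pair is uneven after its own trade with conditional probability at least $1/3$. So in the resulting graph, which has the law of $H$, the quantity $\Phi$ is the sum of $m$ supermartingale increments of absolute value at most one. Azuma's inequality gives
\begin{equation}\label{eq:azuma}
\p{\Phi(H,\pi)\ge\gamma m}\le e^{-\gamma^2m/2}.
\end{equation}

Next fix a bad $H$. For $A\in\{D,B\setminus D\}$, call $x,x'\in C'$ \emph{$A$-twins} if they have the same neighbours in $A\setminus\{x,x'\}$. This is an equivalence relation, since $C$ is contained in $A$ or disjoint from it. If $w\in A$ is a neighbour of $x$, then all $A$-twins of $x$ other than $w$ are adjacent to $w$. So every class has size at most $0.8|C|+1\le0.85|C'|$, and the classes can be grouped into two sets of size at least $0.15|C'|$.

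Doing this for both choices of $A$ arranges $C'$ in a $2\times2$ table whose rows and columns have size at least $0.15|C'|$. Any two entries on different diagonals form a row or a column, so on one of the diagonals both entries have size at least $0.075|C'|\ge0.07|C|$. If $x$ and $x'$ are taken from these two entries, then $\Delta(x,x',B)$ meets both $D$ and $B\setminus D$.

Now choose $\pi$ uniformly at random. A given pair is of the above form with probability at least $1/200$. Conditionally on the pair, any other vertex lies in $T$ with probability at most $1/4$. So the pair is active with probability at least $1/400$, while it is uneven with probability at most $2\eps$. Thus $\E{\Phi}\ge(1/1200-2\eps)m\ge2\gamma m$. As $\Phi\le m$, we have $\Phi\ge\gamma m$ for at least a proportion $\gamma$ of all $\pi$. Comparing with \eqref{eq:azuma}, the probability that $H$ is bad is at most $\gamma^{-1}e^{-\gamma^2m/2}$.
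\end{proof}

\begin{cor}\label{cor:persist}
Outside a negligible event, the following holds for every $0\le t\le n$. Let $Y$ be a final cell with $|Y|\ge\max\{L/2,(1-\eps)|Y_t|\}$, and let $B$ be a $t$-block with $|B|\ge L/2$. Then $N(Y)\cap B$ is contained in a single $t$-cell. If moreover $|N(Y)\cap B|\ge L/2$, then $N(Y)\cap B$ is a final cell.
\end{cor}

\begin{proof}
For the first assertion apply Lemma \ref{lem:nosplit} with $C=Y_t$ and $C'=Y_{t+1}$. If $|N(Y)\cap B|\ge L/2$, then the $t$-cell containing $N(Y)\cap B$ is a $(t+1)$-block of size at least $L/2$, and we may repeat the argument up to time $n$. So $N(Y)\cap B$ is contained in a final cell. It is also a union of final cells.
\end{proof}

\subsection{Switching on closed pairs}

For $t$-cells $C$ and $C'$, let $a(C,C')$ be the common degree of the vertices of $C$ into the $t$-block containing $C'$. Suppose that $C$ and $C'$, possibly equal, lie in the $t$-blocks $B$ and $B'$, and that $a(C,C'),a(C',C)\ge1$. Let $X\subseteq C$ and $Y\subseteq C'$ be equal or disjoint. We say that $(X,Y)$ is \emph{closed} at time $t$ if
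\[
N(X)\cap B'\subseteq Y\qquad\text{and}\qquad N(Y)\cap B\subseteq X.
\]
Every edge between $B$ and $B'$ then either joins $X$ to $Y$, in which case we call it \emph{inner}, or has no end in $X\cup Y$, in which case we call it \emph{outer}.

\begin{lem}\label{lem:switch}
Condition on $\cH_t$, and fix $X,Y$ as above with $|X|,|Y|\ge j\ge16s$, where $s\ge1$ is an integer. Each of the following is at most $(4s/j)^s$.
\begin{enumerate}
\item[(a)] The probability that $(X,Y)$ is closed and there are at least $s$ outer edges.
\item[(b)] The probability that $(X,Y)$ is closed, if $B=B'$ and $X\ne Y$.
\item[(c)] If $X=Y$, the probability that $(X,X)$ is closed and at least $s$ outer edges meet $C$, conditioned on any event which is invariant under trades in $B$ between vertices of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b=\max\{a(C,C'),a(C',C)\}$, suppose $(X,Y)$ is closed, and regard the inner edges as ordered pairs in $X\times Y$. There are at least $jb$ such pairs, and each vertex is in at most $2b$ of them. So at least $(j-8s)b\ge j/2$ of them avoid any given $4s$ vertices.

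For each $H$ in the event of (a), fix distinct outer edges $u_1u_1',\ldots,u_su_s'$ with $u_i\in B$ and $u_i'\in B'$. Choose a sequence of vertex-disjoint inner edges $x_1y_1,\ldots,x_sy_s$. For each $i$, switch $x_iy_i$ and $u_iu_i'$ for $x_iu_i'$ and $u_iy_i$. The new edges are distinct, and they were absent because $(X,Y)$ was closed. So we obtain a simple graph with the same history. Different sequences give different graphs, so we obtain at least $(j/2)^s$ graphs from $H$. In any one of them, the $2s$ new edges are the edges between $B$ and $B'$ with exactly one end in $X\cup Y$. There are at most $s^s$ ways to pair up $2s$ edges, and at most two ways to switch back each pair. Thus each graph arises from at most $(2s)^s$ graphs $H$, and (a) follows by double counting.

For (b), let the $u_iu_i'$ be fixed vertex-disjoint inner edges with $u_i\in Y$ and $u_i'\in X$, and choose the $x_iy_i$ disjoint from them. The new edges are now exactly the edges inside $X$ or inside $Y$, and the count is the same. For (c), proceed as in (a) with every $u_i\in C$. The $i$th switching is then a trade in $B$ between $x_i$ and $u_i$, so all the graphs we construct lie in the conditioning event.
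\end{proof}

\section{Large Cells of the Final Partition}\label{sec:large}

In this section we prove Theorem \ref{thm:structure}. From here on $d(Y,X)$ also denotes the quotient matrix of $P^v$.

\subsection{Cores and tight cells}

Two final cells $X,Y$, possibly equal, are \emph{adjacent} if $d(Y,X)\ge1$. For a set $F$ of final cells and $Y\in F$, let $\deg_F(Y)=\sum_{X\in F}d(Y,X)$. The \emph{core} of $F$ is obtained by repeatedly deleting cells of degree at most one. Its union is the vertex set of the $2$-core of the graph induced by $\bigcup F$, and the core of a connected set is connected or empty. We say that $F$ is \emph{branching} if it is connected, every cell has degree at least two in $F$, and some cell has degree at least three. A graph is a pseudoforest if and only if its $2$-core has no vertex of degree at least three, which gives the following.

\begin{obs}\label{obs:branching}
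The union of a set of final cells induces a pseudoforest if and only if the set has no branching subset.
\end{obs}

Call a final cell $Y$ \emph{tight at time $t$} if $|Y|\ge L$ and $|Y_t\setminus Y|\le5r$. In that case $|Y|\ge(1-\eps)|Y_t|$, so distinct tight cells lie in distinct $t$-cells. Suppose the conclusion of Corollary \ref{cor:persist} holds. Then for adjacent cells $X,Y$ which are tight at time $t$,
\begin{equation}\label{eq:tight}
N(Y)\cap X_{t-1}=X\qquad\text{and}\qquad N(X)\cap Y_{t-1}=Y.
\end{equation}
In particular $(X,Y)$ is closed at time $t$, and $d(Y,X)=a(Y_t,X_t)$.

A branching set may contain very many cells, so we cannot take a union bound over all the $t$-cells in which they might lie. The next lemma shows that one cell determines the rest. A \emph{marked cell} is a pair $(C,j)$, where $C$ is a $t$-cell and $j$ is an integer with $L\le j\le|C|\le j+5r$. There are at most $n$ marked cells. Say that $(C,j)$ \emph{points to} $(C',j')$ if
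\[
e(C,C')\ge j\,a(C,C')=j'a(C',C)>0.
\]
This relation is determined by $\cH_t$ and $M_t$.

\begin{lem}\label{lem:determine}
Suppose the conclusion of Corollary \ref{cor:persist} holds, and let $Y$ be tight at time $t$. Then $(Y_t,|Y|)$ points precisely to the marked cells $(X_t,|X|)$ for which $X$ is tight at time $t$ and adjacent to $Y$.
\end{lem}

\begin{proof}
It points to each of these by \eqref{eq:tight}. Conversely, suppose that $(C,j)=(Y_t,|Y|)$ points to $(C',j')$. Let $a=a(C,C')$ and $b=a(C',C)$, and let $B'$ be the $t$-block containing $C'$. The vertices of $C\setminus Y$ contribute at most $5ra<ja$ to $e(C,C')$, so $Y$ has a neighbour in $C'$. By Corollary \ref{cor:persist}, the set $X=N(Y)\cap B'$ is contained in $C'$. Each of its vertices has at most $b$ neighbours in $Y$, so $|X|\ge ja/b=j'\ge L$. By the same corollary $X$ is a final cell, and it is tight because $|C'|\le j'+5r$. Finally \eqref{eq:tight} gives $|X|=ja/b=j'$.
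\end{proof}

\subsection{Bounding the probability of a pattern}

A \emph{pattern} at time $t$ is a connected graph, with loops allowed, whose nodes are distinct $t$-cells $C$, each with an integer $j(C)$ such that $(C,j(C))$ is a marked cell. Writing $C\sim C'$ for adjacency, we require that
\begin{enumerate}
\item[(i)] $a(C,C')\ge1$ whenever $C\sim C'$;
\item[(ii)] the neighbours of any one node lie in distinct $t$-blocks; and
\item[(iii)] $\sum_{C'\sim C}a(C,C')$ is at least two for every node $C$, and at least three for some node.
\end{enumerate}
The pattern is \emph{realized} if there are sets $Y_C\subseteq C$ with $|Y_C|=j(C)$ such that $(Y_C,Y_{C'})$ is closed whenever $C\sim C'$. By \eqref{eq:tight}, a branching set of tight cells $Y$ yields a realized pattern, with nodes $Y_t$ and $j(Y_t)=|Y|$. Let
\[
\beta(C)=\log\binom{|C|}{j(C)}.
\]

\begin{prop}\label{prop:pattern}
Conditionally on $\cH_t$ and $M_t$, a fixed pattern is realized with probability at most $\exp(-\frac1{11}\max_C\beta(C))$.
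\end{prop}

\begin{proof}
For $C\sim C'$ define the weight
\[
w(C,C')=\begin{cases}1&\text{if $C\ne C'$ and $a(C,C')=1$,}\\0.95\min\{a(C,C'),3\}&\text{otherwise,}\end{cases}
\]
and put $p(C,C')=w(C,C')\beta(C)$. For an edge $f=CC'$ of the pattern, let $\theta_f=\max\{p(C,C'),p(C',C)\}$ if $C\ne C'$, and $\theta_f=p(C,C)/2$ if $f$ is a loop. Fix the sets $Y_C$, and let $\cE_f$ be the event that $(Y_C,Y_{C'})$ is closed. We first show that
\begin{equation}\label{eq:product}
\p{\textstyle\bigcap_f\cE_f\ \big|\ \cH_t,M_t}\le\exp\Big(-\sum_f\theta_f\Big).
\end{equation}

Let $f=CC'$, and let $B'$ be the block containing $C'$. We claim that a trade in $B'$ between vertices of $C$ preserves $\cE_g$ for every other edge $g$. Suppose that $\cE_g$ holds, where $g=DD'$, and that the trade changes the neighbourhood of some $y\in Y_D$ in the block of $D'$. If $y$ is one of the two trading vertices, then $D=C$ and $D'\subseteq B'$. Otherwise $y\in B'$, the block of $D'$ contains $C$, and $y$ has a neighbour in $C$. This neighbour lies in $Y_{D'}$, so $D'=C$ and $D\subseteq B'$. In both cases (ii) gives $g=f$, proving the claim.

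Trades are reversible and preserve $M_t$. So we may apply Lemmas \ref{lem:balance} and \ref{lem:switch}(c) to $\cE_f$ while conditioning on $M_t$ and on any collection of the other events $\cE_g$. Under this conditioning we show that $\cE_f$ has probability at most $e^{-p(C,C')}$ if $C\ne C'$, and at most $e^{-p(C,C)/2}$ if $C=C'$. Since the roles of $C$ and $C'$ can be exchanged, this will prove \eqref{eq:product}. Write $N=|C|$, $j=j(C)$, $k=N-j$, $a=a(C,C')$ and $a'=\min\{a,3\}$. We may assume that $k\ge1$, and we have $k\le\eps j$.

Suppose that $C\ne C'$. On $\cE_f$, the vector $(\deg(x,Y_{C'}))_{x\in C}$ equals the vector $z$ which is $a$ on $Y_C$ and $0$ elsewhere. If $a=1$, then by Lemma \ref{lem:balance} each of the $\binom Nk$ rearrangements of $z$ is at least as likely as $z$, as required. If $a\ge2$, choose $a'k$ vertices of $Y_C$ and move one unit from each, so that every vertex of $C\setminus Y_C$ receives $a'$ units. Each move goes from a larger entry to a smaller one. By Lemma \ref{lem:balance} and \eqref{eq:eps}, the number of vectors at least as likely as $z$ is therefore at least
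\[
\binom{j}{a'k}\ge\left(\frac N{9k}\right)^{a'k}\ge e^{p(C,C')}.
\]
Now suppose that $C=C'$. On $\cE_f$, at least $s=\lceil a'k/2\rceil\le2k$ outer edges meet $C\setminus Y_C$. By Lemma \ref{lem:switch}(c) and \eqref{eq:eps}, the probability of $\cE_f$ is at most $(4s/j)^s\le(9k/N)^{a'k/2}\le e^{-p(C,C)/2}$. This proves \eqref{eq:product}.

There are $\exp(\sum_C\beta(C))$ choices for the sets $Y_C$, so it remains to show that $\sum_f\theta_f-\sum_C\beta(C)\ge\max_C\beta(C)/11$. With $w(C)=\sum_{C'\sim C}w(C,C')$, we have
\begin{equation}\label{eq:excess}
\sum_f\theta_f-\sum_C\beta(C)=\sum_C\left(\frac{w(C)}2-1\right)\beta(C)+\frac12\sum_{f=CC'}\big|p(C,C')-p(C',C)\big|.
\end{equation}
Call $C$ a \emph{branch node} if the sum in (iii) is at least three. A branch node has $w(C)\ge2.85$, so $w(C)/2-1\ge w(C)/7$. Its term in \eqref{eq:excess} is thus at least $\sum_{C'\sim C}p(C,C')/7$, and we think of $p(C,C')/7$ as the \emph{share} that $C$ gives to its neighbour $C'$.

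Every other node has at most two neighbours. Since the pattern is connected and has a branch node, each component formed by the other nodes is, ignoring loops, a path $C_1\ldots C_m$ with $C_1$ adjacent to some branch node $C_0$. For $1\le i<m$, the node $C_i$ has weight one towards both of its neighbours, so its term in \eqref{eq:excess} vanishes. The term of $C_m$ is at least $-\beta(C_m)/20$, since $w(C_m)\ge1.9$.

Put $p_0=p(C_0,C_1)$ and $p_i=p(C_i,C_{i-1})$ for $1\le i\le m$, so that $p_i\ge\beta(C_i)$ for all $i$. The nodes of the path, the edges $C_{i-1}C_i$, and the share that $C_0$ gives to $C_1$ together contribute at least
\[
\frac{p_0}7+\frac12\sum_{i=1}^m|p_i-p_{i-1}|-\frac{p_m}{20}\ \ge\ \left(\frac17-\frac1{20}\right)\max_{0\le i\le m}p_i\ \ge\ \frac1{11}\max_{0\le i\le m}\beta(C_i).
\]
Different paths use different nodes, edges and shares. A share of a branch node $C$ which is used by no path is at least $\beta(C)/11$, and all unused edge terms are non-negative. We have bounded \eqref{eq:excess} from below by a sum of non-negative contributions, and for each node $C$ one of them is at least $\beta(C)/11$.
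\end{proof}

\subsection{Going back to the first round}

\begin{prop}\label{prop:back}
Outside a negligible event, the following holds for every $1\le t\le n$. Let $F$ be the core of a connected component of the set of cells which are tight at time $t$. If $F$ is branching, then every cell of $F$ is tight at time $t-1$.
\end{prop}

\begin{proof}
Besides the exceptional events of Lemma \ref{lem:polar} and Corollary \ref{cor:persist}, we exclude two further events.

For the first, fix $t$ and condition on $\cH_t$ and $M_t$. Starting from a marked cell, collect all marked cells reachable by pointing, regard two of them as adjacent if one points to the other, and repeatedly delete those with $\sum_{C'\sim C}a(C,C')\le1$. Keep the result if it is a pattern. This produces a list of at most $n$ patterns, determined by $\cH_t$ and $M_t$. By Proposition \ref{prop:pattern}, the probability that some listed pattern with $\max_C\beta(C)>r$ is realized is at most $ne^{-r/11}$. We exclude this for all $t$. By Lemma \ref{lem:determine} and \eqref{eq:tight}, the pattern given by $F$ is on the list. Calling a non-empty subset $X$ of a $t$-cell $C$ \emph{cheap} if $\binom{|C|}{|X|}\le e^r$, we conclude that every cell of $F$ is cheap.

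For the second, condition only on $\cH_t$. There are at most $ne^r$ cheap sets. Apply Lemma \ref{lem:switch}(a) and (b), with $s=r$ and $j=L$, to all eligible pairs of cheap sets of size at least $L$. The probability that any of these events occurs is at most $2(ne^r)^2(4r/L)^r\le2n^2e^{-r}$, and we exclude this for all $t$ as well. If $X,Y\in F$ are adjacent, then $(X,Y)$ is closed by \eqref{eq:tight}. It follows that $(X,Y)$ has fewer than $r$ outer edges, and that $X_{t-1}\ne Y_{t-1}$ unless $X=Y$. Every edge from $Y_{t-1}\setminus Y$ to $X_{t-1}$ is then outer, so
\begin{equation}\label{eq:few}
\text{fewer than $2r$ vertices of $Y_{t-1}\setminus Y$ have a neighbour in $X_{t-1}$.}
\end{equation}

Now let $Y\in F$. As $\deg_F(Y)\ge2$, we can choose one or two cells $X\in F$ adjacent to $Y$ so that the vertices of $Y$ have $a\ge2$ neighbours in the union $W$ of the corresponding sets $X_{t-1}$. By \eqref{eq:few}, fewer than $4r$ vertices of $Y_{t-1}\setminus Y$ have a neighbour in $W$. By Lemma \ref{lem:polar} at time $t-1$, fewer than $r$ have none. Hence $|Y_{t-1}\setminus Y|\le5r$.
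\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Assume that the conclusions of Corollary \ref{cor:persist} and Proposition \ref{prop:back} hold, and that the conclusion of the theorem fails. Since $\{v\}$ and $U$ are unions of final cells, so is $K$. Final cells of size at least $L$ lie in $U$, so a connected set of such cells which meets $K$ lies entirely in $K$.

By Observation \ref{obs:branching}, $K$ contains a branching set of cells of size at least $L$, and these are tight at time $n$. Suppose that $K$ contains a branching set of cells which are tight at time $t\ge1$. This set lies in the core of some component of the tight cells. That core is then branching and lies in $K$, and by Proposition \ref{prop:back} its cells are tight at time $t-1$. By induction, $K$ contains a cell $Y$ which is tight at time $0$.

Call a final cell $Z\subseteq U$ \emph{dominant} if $|Z|\ge(1-\eps)|Z_{-1}|$. The cell $Y$ is dominant, since $|Y_{-1}\setminus Y|\le5r+1\le\eps L$. Let $Z$ be dominant, and let $B\subseteq U$ be a cell of $P$ containing a neighbour of $Z$. As $P$ is equitable,
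\[
|N(Z)\cap B|\ge\frac{|Z|}{|Z_{-1}|}\,|B|\ge(1-\eps)|B|\ge L/2.
\]
By Corollary \ref{cor:persist} with $t=0$, the set $N(Z)\cap B$ is a final cell, and so it is dominant. The union of the dominant cells is therefore closed under adjacency in $H[U]$. It meets $K$, so it contains $v$. But the final cell $\{v\}$ is not dominant, a contradiction.
\end{proof}

\section{The Algorithm}\label{sec:alg}

\subsection{Objects and labelling cosets}

A \emph{labelling} of a finite set $S$ is a bijection $S\to[|S|]$. A \emph{labelling coset} is a set $\{\tau\circ\sigma:\sigma\in\Gamma\}$, where $\tau$ is a labelling and $\Gamma$ is a group of permutations of $S$. It is stored as $\tau$ together with polynomially many generators of $\Gamma$. The \emph{objects} on $S$ are the elements of $S$, the labelling cosets of $S$, and all finite sets and tuples of objects. Integers and strings can be encoded as objects built from the empty set, and multisets as sets of pairs (element, multiplicity).

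A bijection $\phi:S\to S'$ maps objects on $S$ to objects on $S'$, sending a coset $\Lambda$ to $\{\tau\circ\phi^{-1}:\tau\in\Lambda\}$. For an object $O$ and an ordered partition $Q$ of $S$, let $\Aut(O,Q)$ be the group of permutations of $S$ which fix $O$ and each cell of $Q$. We use the following theorem, which extends work of Luks \cite{Luk} and of Arvind, Das, K\"obler and Toda \cite{ADKT} on hypergraphs.

\begin{thm}[{\cite[Theorem 17]{SW}}]\label{thm:SW}
There is a deterministic algorithm which, given an object $O$ on $S$ and an ordered partition $Q$ of $S$ into cells of size at most $k$, computes a labelling coset of the form $\CL(O,Q)=\{\tau\circ\sigma:\sigma\in\Aut(O,Q)\}$, in such a way that $\CL(\phi O,\phi Q)=\phi\,\CL(O,Q)$ for every bijection $\phi:S\to S'$. Its running time is $2^{O(k)}$ times a polynomial in the size of the input.
\end{thm}

\subsection{The recursive procedure}

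Fix an integer $L\ge6$. The input of the procedure is a coloured graph $G$. Let $P$ be its stable partition, let $S$ be the union of the cells of $P$ of size less than $L$, and let $U$ be the union of the other cells. The procedure returns a labelling $\lambda$ of $V(G)$ and a set $\Sigma$ of automorphisms of $G$ such that
\begin{enumerate}
\item[(A)] the relabelled coloured graph $\lambda(G)$ depends only on the isomorphism type of $G$; and
\item[(B)] the restrictions of the elements of $\Sigma$ to $S$ generate the restriction of $\Aut(G)$ to $S$.
\end{enumerate}

\medskip\noindent\textbf{Step 1.} Compute $P$, and let $H$ be the flip of $G$, coloured by $P$. Then $\Aut(G)=\Aut(H)$. Isomorphic inputs are flipped between the same pairs of colours, so it suffices to label $H$ canonically.

\medskip\noindent\textbf{Step 2.} For the vertex set $K$ of each component of $H[U]$, construct an object $O_K$ on $S$ as follows. The object also records which of the three cases applies.

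Give each $x\in K$ the \emph{tag} consisting of its colour and the set $N(x)\cap S$. Encode a rooted subtree of $H[K]$ recursively, by the tag of its root and the multiset of the encodings of the subtrees at its children. If $H[K]$ is a tree, let $O_K$ be the set of its encodings over all choices of root. If $H[K]$ is unicyclic, list the encodings of the trees hanging from the cycle in cyclic order, and let $O_K$ be the set of these lists over all starting points and both directions.

If $H[K]$ has more than one cycle, then do the following for each $v\in K$. Compute $P^v$ in the whole of $H$, and let $G_v$ be the graph $H[S\cup K]$ coloured by $P^v$. Since $S$ and $K$ are unions of cells of $P^v$, this colouring is equitable, and $S$ is a union of cells of size less than $L$. Call the procedure on $G_v$, obtaining $\lambda_v$ and $\Sigma_v$, and let $\Lambda_v=\{\lambda_v\circ\alpha:\alpha\in\langle\Sigma_v\rangle\}$. Each element of $\Lambda_v$ orders $S$, and these orderings form a labelling coset $\Lambda_v^S$ of $S$. Let $c_v$ be the graph $H[S\cup K]$, with its colours from $P$, relabelled by $\lambda_v$. Put
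\[
O_K=\{(c_v,\Lambda_v^S):v\in K\}.
\]

\medskip\noindent\textbf{Step 3.} Let $O$ be the pair consisting of the edge set of $H[S]$ and the multiset of the $O_K$. Let $Q$ be the restriction of $P$ to $S$, and compute $\CL(O,Q)$ using Theorem \ref{thm:SW}.

\medskip\noindent\textbf{Step 4.} Any labelling $\tau$ of $S$ is extended to a labelling $\lambda^\tau$ of $V(H)$ as follows. If $H[K]$ has at most one cycle, use $\tau$ to turn the tags into strings, and order $K$ canonically as a tree or unicyclic graph coloured by these strings. (Use the algorithm for rooted trees in \cite{AHU}, minimizing over all roots, or over all starting points and directions.) Otherwise, choose $v\in K$ and $\mu\in\Lambda_v$ for which
\begin{equation}\label{eq:lex}
\big(c_v,\ \mu(\tau^{-1}(1)),\ldots,\mu(\tau^{-1}(|S|))\big)
\end{equation}
is lexicographically least, and order $K$ by $\mu$. This takes polynomial time using a chain of point stabilizers. Each $K$ now gives an ordered coloured graph $H[S\cup K]$, in which $S$ comes first and is ordered by $\tau$. Sort the components according to these ordered graphs, and let $\lambda^\tau$ list $S$ followed by the sorted components.

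Choose any $\tau\in\CL(O,Q)$. Return $\lambda=\lambda^\tau$, and let $\Sigma$ consist of the permutations $(\lambda^\tau)^{-1}\circ\lambda^{\tau\circ\sigma}$, where $\sigma$ ranges over the generators of $\Aut(O,Q)$.

\begin{prop}\label{prop:correct}
The procedure terminates, and its output satisfies \textup{(A)} and \textup{(B)}. On inputs with at most $n$ vertices, each call takes time $2^{O(L)}n^{O(1)}$, not counting the time spent in recursive calls.
\end{prop}

\begin{proof}
The graph $G_v$ has fewer than $|U|$ vertices in cells of size at least $L$, so the procedure terminates and we may use induction on $|U|$. All objects have polynomial size, so the time bound follows from Theorem \ref{thm:SW}.

By (A) and (B) for $G_v$, the restrictions to $S$ of the elements of $\Lambda_v$ are exactly the restrictions of all isomorphisms from $G_v$ to its canonical form $\lambda_v(G_v)$. Consequently an isomorphism $\phi$ between two inputs carries $(c_v,\Lambda_v^S)$ to the pair constructed for $\phi(v)$. It therefore carries $O_K$ to $O_{\phi(K)}$ in all three cases, and $(O,Q)$ to the corresponding pair for the second input. In particular, every automorphism of $H$ restricts to an element of $\Aut(O,Q)$.

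Conversely, let $\sigma\in\Aut(O,Q)$. There is a permutation $K\mapsto K'$ of the components with $\sigma O_K=O_{K'}$. We claim that $\sigma$ extends to an isomorphism $H[S\cup K]\to H[S\cup K']$. For trees and unicyclic components this is immediate from the encoding. In the third case, take $v\in K$ and $v'\in K'$ with $c_v=c_{v'}$ and $\sigma\Lambda_v^S=\Lambda_{v'}^S$. Some $\mu\in\Lambda_{v'}$ is then such that $\mu\circ\sigma$ and $\lambda_v$ order $S$ in the same way. Since $c_v$ records the colours, $\mu(S)=\lambda_v(S)$, and so $\mu\circ\sigma=\lambda_v$ on $S$. Thus $\mu^{-1}\circ\lambda_v$ is the required extension. There are no edges between different components, so these extensions combine to an automorphism of $H$. We have shown that $\Aut(O,Q)$ is the restriction of $\Aut(H)$ to $S$.

The least value of \eqref{eq:lex} is an isomorphism invariant of $(H,\tau,K)$, and it determines the ordered coloured graph $H[S\cup K]$. So $\lambda^\tau(H)$ depends only on the isomorphism type of $(H,\tau)$, however ties are broken. By the previous paragraph and Theorem \ref{thm:SW}, for $\tau\in\CL(O,Q)$ this type depends only on the isomorphism type of $H$. This proves (A). It also shows that $(\lambda^\tau)^{-1}\circ\lambda^{\tau\circ\sigma}$ is an automorphism. Its restriction to $S$ is $\sigma$, which proves (B).
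\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

On an input with $n\ge2$ vertices, we run the procedure with
\[
L=\left\lceil\max\{6,\ \kappa\log n,\ c^{-1}q\log(2n)\}\right\rceil,
\]
keeping this value of $L$ in all recursive calls. By Proposition \ref{prop:correct} this is a canonical labelling algorithm, and its running time is at most $n^{O(q)}$ times the total number $R$ of calls.

By refinement-invariance, we may condition so that $G$ is uniform on a class $\cG(P,d)$, where $P$ is its stable partition. Write $\|R\|_q=\E{R^q}^{1/q}$. We show by induction on $|U|$ that
\begin{equation}\label{eq:calls}
\|R\|_q\le2n+2
\end{equation}
for every such class on at most $n$ vertices. If $U$ is empty then $R=1$.

The flipped graph $H$ is uniform on a sparse class. For $v\in U$, let $R_v$ be the number of calls caused by the call on $G_v$, including that call itself, with $R_v=0$ if it is not made. Let $\cE_v$ be the event that the conclusion of Theorem \ref{thm:structure} fails for $v$, so that $\p{\cE_v}\le(2n)^{-q}$.

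Outside $\cE_v$, the cells of $G_v$ of size at least $L$ induce a pseudoforest. Flipping $G_v$ does not alter this pseudoforest, because a pair of such cells which is flipped spans a graph of minimum degree greater than $L/2\ge3$. So the call on $G_v$ makes no further calls, and $R_v\le1$.

Now condition on $P^v$ and its quotient matrix. These determine $K$ and the number of edges of $H[K]$, and hence whether the call on $G_v$ is made. By Observation \ref{obs:branching} they also determine whether $\cE_v$ occurs. By Observation \ref{obs:uniform} with $t=n$, the graph $H$ is uniform among all graphs with this equitable partition and quotient matrix. Its parts between different pairs of cells are independent, so $G_v$ is uniform on the corresponding class of graphs on $S\cup K$. The induction hypothesis applies to this class, and gives
\[
\|R_v\|_q\le1+\p{\cE_v}^{1/q}(2n+2)\le1+\frac{n+1}n.
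\]
Since $R=1+\sum_{v\in U}R_v$, Minkowski's inequality yields $\|R\|_q\le1+n+(n+1)$. This is \eqref{eq:calls}, and the theorem follows. \qed

\end{document}
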